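\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem,fullpage}
\DeclareMathOperator{\IKM}{\mathbf{IKM}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\sC}{\mathscr C}
\newcommand{\sM}{\mathscr M}
\newcommand{\D}{\mathrm d}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title{Frobenius Operators and Completeness of Sum Rules for Bessel Moments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a converse to the sum rules of Bailey--Borwein--Broadhurst--Glasser and Zhou, for Bessel moments with sufficiently many factors, regarded as formal periods. The main step establishes, in all sufficiently large degrees, the conjecture of Broadhurst--Roberts that the motivic Galois group of these moments is a full orthogonal or symplectic similitude group.
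\end{abstract}

\section{Introduction}
Write $I_0$ and $K_0$ for the modified Bessel functions of order zero. The convergent integrals
\[
\IKM(a,k-a;c):=\int_0^\infty[I_0(t)]^a[K_0(t)]^{k-a}t^c\,\D t,\qquad c\in\mathbb Z_{\ge0},
\]
are the Bessel moments with $k$ factors. For $k=2M$, put $\Xi_M:=(\pi I_0+iK_0)^MK_0^M$. Zhou \cite{Z1} proved that
\begin{align}
\int_0^\infty\operatorname{Re}\Xi_M(t)\,t^c\,\D t&=0&&(c\equiv M\bmod2,\ c\le M-2),\label{Z}\\
\int_0^\infty\operatorname{Im}\Xi_M(t)\,t^c\,\D t&\in\pi^{M+1}\Q&&(c\not\equiv M\bmod 2).\label{Y}
\end{align}
The first family is the B$^3$G sum rule conjectured in \cite{BBBG}. The integral in the second vanishes for $c\le M-3$, and otherwise yields the Crandall numbers of \cite{Br} and their generalizations.

Fres\'an--Sabbah--Yu \cite{FSY1,FSY2}, following Yun \cite{Yun}, attached a motive $\mathrm M_k$ to the moments with odd $c$. They reproved the vanishing sum rules homologically and established quadratic relations of the shape predicted in \cite{BR}; see also \cite{Z3}. The case of even $c$ was treated by Chuang--Yu \cite{CY} and Lim--Tu--Yu \cite{LTY}. These works produce relations, and hence upper bounds for dimensions. They leave open whether there are further relations. For small $k$ there are: one has $\sqrt{15}\IKM(1,4;1)=2\pi\IKM(2,3;1)$ and $9\pi^2\IKM(4,4;1)=14\IKM(2,6;1)$ \cite{Z2}. The general expectation is as follows.

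\begin{conjecture}[Broadhurst--Roberts, see {\cite[\S1]{FSY2}}]\label{conj}
The motivic Galois group of $\mathrm M_k$ is the full group of orthogonal similitudes for odd $k$, and of symplectic similitudes for even $k$.
\end{conjecture}

We are not aware of earlier results on this conjecture, or on the irreducibility of $\mathrm M_k$, beyond the small values of $k$ where the motive comes from a modular form. Here we prove Conjecture~\ref{conj}, and its analogue for even $c$, for all sufficiently large $k$ (Theorem~\ref{thm:G}). We deduce a converse to Zhou's theorem (Theorem~\ref{thm:converse}). For large $k$ and each $c$, \eqref{Z} and \eqref{Y} are the \emph{only} linear relations over $\Qb(\pi)$ among the moments specified there. In particular, the range of $c$ in \eqref{Z} is optimal even if the coefficients may be changed, and there is no such sum rule for odd $k$.

The converse concerns formal periods \cite{HMS}, that is, relations that follow from linearity, changes of variables and the Stokes formula. In this form it is unconditional. Its counterpart for real numbers follows if one grants Grothendieck's period conjecture.

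Section~\ref{sec:2} collects known facts (\S\ref{sec:basic}) and proves two opposite estimates for a hypothetical summand of the motive. Vanishing cycles show that its Hodge numbers keep away from the extremes (\S\ref{sec:nodes}), while the Cartier operator shows that they cannot (\S\ref{sec:cartier}). Conjecture~\ref{conj} is treated in \S\ref{sec:BR} and the sum rules in \S\ref{sec:sum}. The role of the singular reductions was found in \cite{Yun,FSY1}. Our expansion of the Cartier operator follows Katz \cite{Ka1} and Beukers--Vlasenko \cite{BV}, and our determinant estimate is modelled on Mazur's comparison of Newton and Hodge polygons.

\section{Frobenius operators involving Bessel moments}\label{sec:2}
\subsection{Basic properties of Kloosterman motives}\label{sec:basic}
Throughout, $k$ is large and $\varepsilon\in\{0,1\}$ is the parity of $c+1$. Let $g=\sum_{i=1}^k(y_i+y_i^{-1})$ and $U=\{g\ne0\}\subset\mathbb G_m^k$. If $n\ge1$ and every monomial $y^{\mathbf e}$ of a Laurent polynomial $h$ has $\sum|e_i|\le n$, we define a form of \emph{order} $n$ by
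\[
[n;h]:=(n-1)!\,\frac h{g^n}\,\frac{\D y}y,\qquad \frac{\D y}y:=\bigwedge_{i}\frac{\D y_i}{y_i},\qquad\omega_n:=[n;1].
\]
Permutations and inversions of the $y_i$, and the map $y\mapsto-y$, act on all $\omega_n$ with $n\equiv\varepsilon\bmod2$ through one character. The corresponding part of the Nori motive $H^k(U)$ is $H$ if $\varepsilon=1$, and $H\oplus\Q(-k)$ if $\varepsilon=0$. The last summand is spanned by $\D y/y$. The Laplace transform $(n-1)!g^{-n}=\int_0^\infty t^{n-1}e^{-tg}\D t$ identifies $H$ with the part of weight $\le k+2$ of the cohomology studied in \cite{FSY1,FSY2} ($\varepsilon=0$) and \cite{CY,LTY} ($\varepsilon=1$). We use the same letter for a motive and its de Rham realization.

The \emph{levels} are the integers $n\equiv\varepsilon\bmod 2$ in $[1,k]$, with $n=k$ omitted if $k$ is even. They are permuted by $n\mapsto n^*$, where $n^*=k+1-n$ for odd $k$ and $n^*=k-n$ for even $k$. We speak of the \emph{resonant case} when $k/2$ is a level. The following facts are known.

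\begin{enumerate}[label=(KM\arabic*),leftmargin=*]
\item\label{K1} The $\omega_n$, for $n$ a level, form a basis of $H$. The part $V\subseteq H$ of weight $k+1$ equals $H$, except in the resonant case. There $H/V\cong\Q(-k/2-1)$ is generated by $\omega_{k/2}$, and $\omega_n\in V$ for $n<k/2$. For $\varepsilon=0$, $V=\mathrm M_k$. See \cite[\S\S3--4]{FSY1}, \cite[\S3]{CY}, \cite[\S3.1]{LTY}.
\item\label{K2} There is a perfect $(-1)^{k+1}$-symmetric pairing $V\otimes V\to\Q(-k-1)$. The Hodge numbers of $V$ are $0$ or $1$, and its Hodge flag is induced by the subspaces $\langle\omega_j:j\le n\rangle$. The upper half of this flag is computed in \cite[\S4]{FSY1}. The lower half follows from the triangular shape of the pairing \cite[\S3]{FSY2}, \cite[\S3]{CY}.
\item\label{K3} If $k$ is even and $p\in(k/4,k/2]$ is prime, inertia at $p$ acts nontrivially by transvections on the $\ell$-adic realization of $V$, $\ell\ne p$ \cite[\S5.1]{FSY1}, \cite[\S3.1]{LTY}.
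\item\label{K4} Let $A$ consist of the integers $a$ with $0\le a<k/2$, omitting $a=0$ if $c$ is odd. The Betti homology of $H$ has a basis $(\gamma_a)_{a\in A}$ with $\int_{\gamma_a}\omega_{c+1}=2^{-c}(\pi i)^a\IKM(a,k-a;c)$ \cite{FSY2,CY}. The passage from twisted to classical periods is in the appendix of \cite{FSY2}.
\end{enumerate}

Let $G$ be the motivic Galois group of $V$ in the de Rham realization. It is reductive, because $V$ is pure \cite[Ch.~10]{HMS}. The \emph{level} of a nonzero $\mu\in H^\vee$ is the least $n$ with $\mu(\omega_n)\ne0$. For $W\subseteq V^\vee$, let $\widetilde W$ be its preimage in $H^\vee$. The \emph{levels of $W$} are those of the nonzero elements of $\widetilde W$.

A cocharacter of $G^\circ$ with distinct weights splits the Hodge filtration. So a $G^\circ$-stable subspace $W\subseteq V^\vee\otimes\Qb$ is a sum of weight lines. It is therefore determined by its levels, and is defined over $\Q$. We call such a $W$ \emph{balanced} if the pairing is nondegenerate on it. Equivalently, its set of levels is stable under $n\mapsto n^*$. By Hodge symmetry, $G$-stable subspaces are balanced.

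Let $q$ be an odd prime and $\mathbb K=\Q_q(\sqrt q)$. We need one general theorem of $q$-adic Hodge theory.
\begin{enumerate}[label=(HK),leftmargin=*]
\item\label{HK} The Weil group of $\Q_q$ acts on $H^k(U)\otimes\Qb_q$, preserves submotives, and acts on $V$ through $G$ \cite[\S4]{DN}. For every smooth affine model of $U_{\mathbb K}$ over $\mathcal O_{\mathbb K}$ to which $\operatorname{Gal}(\mathbb K/\Q_q)$ extends, restriction to the Monsky--Washnitzer (MW) cohomology of the model is equivariant. On the target, the action comes from Frobenius and from the action of inertia on the special fibre.
\end{enumerate}
The last assertion is the functoriality of Hyodo--Kato cohomology of dagger varieties \cite{CN}, combined with its comparison with the algebraic theory \cite[Theorem 5.3]{Sh}; see also \cite{BGV}.

Fix a geometric Frobenius $\phi$ in the Weil group of $\mathbb K$, and put $\sC=q^k\phi^{-1}$. It acts on functionals by $\mu\mapsto\mu\circ\sC$. On $V^\vee$ it is a similitude with multiplier $q^{k-1}$. On $(H/V)^\vee$, in the resonant case, it is multiplication by $q^{k/2-1}$.

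We extend functionals on $H$ by zero on the complementary summands of $H^k(U)$. Let $\sM\subseteq H^\vee\otimes\Q_q$ consist of those that factor through the MW cohomology of $U_{\mathbb Z_q}$. Inertia fixes $\sM$. Since MW cohomology is finite-dimensional and separated \cite{GK}, each $\mu\in\sM$ is continuous. So $\mu(y^{\mathbf e}g^{-n}\D y/y)$ grows subexponentially, and the factor $(n-1)!$ gives
\begin{equation}\label{decay}
\mu[n;y^{\mathbf e}]\longrightarrow0\quad(n\to\infty),\quad\text{uniformly in }\mathbf e.
\end{equation}
Put $B_q=\{b\equiv k\bmod2:0<b\le k,\ q\mid b\}$ and $m=|B_q|$. We measure eigenvalues through a fixed embedding $\Qb_q\to\mathbb C$.
\begin{enumerate}[label=(KM\arabic*),leftmargin=*,start=5]
\item\label{K5} $\sM$ has codimension at most $m$, and the eigenvalues of $\sC$ on $\sM$ have modulus at most $q^{(k-1)/2}$.
\end{enumerate}
Indeed, algebraic forms are dense, so they span MW cohomology. The relevant cohomology in characteristic $q$ lies in a single degree \cite[\S3]{FSY1}, and its dimension and weights are recorded in \cite[\S2.1]{LTY}, following \cite{FW}.

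Finally, we put $R:=k^{0.53}$.

\subsection{Applications to vanishing cycles}\label{sec:nodes}
In this subsection $v=v_q$. For $b\in B_q$, set $e=v(b)$, choose signs with $\sum\epsilon_i=b$, and substitute $y_i=\epsilon_i(1+q^{e/2}x_i)$. The ring $\mathcal O_{\mathbb K}[x,(y_1\cdots y_k)^{-1},q^e/g]$ is a smooth model of $U_{\mathbb K}$. Its special fibre is the complement of the affine quadric $\sum\epsilon_ix_i^2=-2b/q^e$, whose $H^k$ is one-dimensional. In the overconvergent coordinates $u_i=q^{e/2}x_i(1+q^{e/2}x_i)^{-1/2}$ we have
\[
g=2b+\sum\epsilon_iu_i^2,\qquad \D y_i/y_i=(1+u_i^2/4)^{-1/2}\D u_i.
\]
Define $\delta_b(\omega)$ by $\omega=\delta_b(\omega)\,\D u/g$ in the MW cohomology of this model. By \ref{HK} and a count of points on the quadric,
\begin{equation}\label{signs}
\delta_b\circ\sC=\begin{cases}\Bigl(\dfrac{(-1)^{(b+1)/2}\,2b/q^e}{q}\Bigr)q^{(k-1)/2}\,\delta_b,&k\text{ odd},\\[8pt]
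\Bigl(\dfrac{-1}q\Bigr)^{b/2}q^{k/2-1}\,\delta_b,&k\text{ even}.\end{cases}
\end{equation}
An element of inertia that changes the sign of $\sqrt q$ multiplies $\delta_b$ by $(-1)^{ek}$.

\begin{lemma}[General position]\label{lem:nodes}
Suppose that $q^3>15k$, and that $q^2\nmid k-2l$ for $-1\le l\le2m$.
\begin{enumerate}[label=\rm(\alph*)]
\item Any $r$ of the $\delta_b$ are linearly independent on the first $r$ basis vectors $\omega_n$.
\item For odd $k$, $H^\vee$ is the direct sum of $\sM$ and the lines spanned by the $\delta_b$. The sum $E$ of the nontrivial isotypic components for inertia is spanned by the $\delta_b$ with $v(b)$ odd.
\item For even $k$, the sum $E\subseteq V^\vee$ of the generalized eigenspaces of $\sC$ with eigenvalues of modulus $<q^{(k-1)/2}$ is spanned by all the $\delta_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\langle n,P\rangle$ for the class of $(n-1)!P(u)g^{-n}\D u$. Monomials with an odd exponent give zero, by symmetry. For $P=\prod u_i^{2\nu_i}$, integration by parts gives
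\[
2b\langle n+1,P\rangle=(n-\tfrac k2-\textstyle\sum\nu_i)\langle n,P\rangle,\qquad 2\epsilon_i\langle n+1,u_i^2P\rangle=(2\nu_i+1)\langle n,P\rangle.
\]
Hence, if $k$ is odd or $n\le k/2$,
\begin{equation}\label{delta}
\delta_b(\omega_n)=\kappa_n(2b)^{1-n}f_n,\qquad f_n=\sum_{i\ge0}\frac{c_i(b)(2b)^i}{(\xi)_i},\qquad \xi=\frac k2-n+1.
\end{equation}
Here $(\xi)_i$ is the rising factorial, $\kappa_n=\prod_{l=1}^{n-1}(l-k/2)\ne0$, and
\[
\sum_ic_i(b)X^i=F(X)^{\frac{k+b}2}F(-X)^{\frac{k-b}2},\qquad F(X)=\sum_\nu\frac{(1/2)_\nu^2}{\nu!}\Bigl(\frac X4\Bigr)^\nu\in1+X\mathbb Z_q[[X]].
\]
By the binomial series, $i!\,c_i(b)\in\mathbb Z_q[b]$, and $c_i(-b)=(-1)^ic_i(b)$.

Put $b=qz$ and let $n\le2m$. The $i$th term of $f_n$ is a polynomial in $z^2$. For $i=1,2$, its coefficients have valuation at least $2-v((\xi)_i)\ge1$, by hypothesis. For $i\ge3$, we use $v((\xi)_i)\le v(i!)+\max_{l<i}v(\xi+l)$. The valuation is then at least
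\begin{equation}\label{tail}
i-2v(i!)-\lfloor\log_q(5k+10i)\rfloor,
\end{equation}
which is positive and tends to infinity. Thus $f_n\in1+q\mathbb Z_q\langle z^2\rangle$, where $\mathbb Z_q\langle\cdot\rangle$ denotes restricted power series.

Let $n_1<\dots<n_r$ be the first $r$ levels. The series $z^{2(r-i)}f_{n_i}$ reduce modulo $q$ to $z^{2(r-i)}$. They therefore form a basis of $\mathbb Z_q\langle z^2\rangle$ modulo any monic polynomial of degree $r$ in $z^2$. So, up to nonzero diagonal factors, $(\delta_b(\omega_{n_i}))$ is a Vandermonde matrix times an element of $\mathrm{GL}_r(\mathbb Z_q)$. This proves (a).

For odd $k$, replace each $n_i$ by $n_i+2q^N$ with $N\ge3$. The valuation of $\xi+l$, for $l<i$, changes only if $q^N\le k+2i$. In that case the new value of $|2(\xi+l)|$ is at most $5k+10i$. Thus \eqref{tail} persists, and we obtain the same Vandermonde matrix for every $N$. Since $v(b)\ge1$ and $v(\kappa_n)\le n/(q-1)+O(\log n)$, every nontrivial combination of the $\delta_b$ is unbounded on the $\omega_n$. By \eqref{decay} it does not lie in $\sM$. Now (b) follows from \ref{K5}.

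For even $k$, the eigenvalues on $V^\vee$ are symmetric under $\lambda\mapsto q^{k-1}/\lambda$. By \ref{K5}, at most $m$ of them have modulus $>q^{(k-1)/2}$. So $\dim E\le m$, and (c) follows from (a) and \eqref{signs}.
\end{proof}

\begin{proposition}\label{prop:far}
Let $W\subseteq V^\vee$ be $G$-stable. If $W$ does not have the lowest level, then it has no level $\le R$.
\end{proposition}
\begin{proof}
Suppose that the least level of $W$ is the $j$th one, with $2\le j\le R$. We choose a prime $q\equiv11\bmod12$ satisfying the hypotheses of Lemma~\ref{lem:nodes}, with
\[
2j\le k/q<2j+1\quad\text{if }j\le100,\qquad\qquad2.1j\le k/q\le2.2j\quad\text{if }j>100.
\]
To see that this is possible, put $Q=k/j\ge k^{0.47}$. The range contains $\gg Q/\log Q$ primes in this residue class. An excluded prime satisfies $sq^2=k-2l$ with $1\le s\ll k/Q^2$ and $|l|\le3j$. Each $s$ accounts for $O(1+j/Q)$ primes, so only $O(k^{0.12})$ are excluded.

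Let $E=E^+\oplus E^-$ be the decomposition according to the sign in \eqref{signs}. We claim that
\begin{equation}\label{dims}
\dim E\ge j,\qquad\dim E^\pm\le j-1.
\end{equation}
For even $k$, the signs alternate as $b$ runs through $2q,4q,\dots,2mq$, and $j\le m\le1.1j$. This gives \eqref{dims}.

For odd $k$, $E$ is spanned by the $\delta_{qz}$ with $z\le k/q$ prime to $2q$. The signs at $z$ and $3z$ are opposite, since $(\frac{-3}q)=-1$. If $j\le100$, there are exactly $j$ values of $z$, including $1$ and $3$. If $j>100$, there are between $j$ and $1.1j+1$ values, including at least $j/5$ disjoint pairs $\{z,3z\}$ with $3\nmid z$. So \eqref{dims} holds again.

The Weil group preserves $W$ and its complement $W^\perp$, and $E^\pm$ is defined by eigenvalues. Hence $E^\pm=(E^\pm\cap W)\oplus(E^\pm\cap W^\perp)$. Elements of $W$ kill the first $j-1$ basis vectors, so $E^\pm\cap W=0$ by \eqref{dims} and Lemma~\ref{lem:nodes}(a). Thus $E\subseteq W^\perp$. On the first $j$ basis vectors, $E$ has rank $j$. But $W^\perp$ lacks the $j$th level, so it has rank $j-1$ there. This is a contradiction.
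\end{proof}

\subsection{Applications to the Cartier operator}\label{sec:cartier}
We now work at the largest prime $p\le k$ if $k$ is odd, and at the largest prime $p\le M=k/2$ if $k$ is even. Put $\sigma=k-p$ or $\sigma=k-2p$, respectively, and $\rho=\sigma/2$. Then $\sigma+3<R$ by \cite{BHP}. From here on $v=v_p$, and unmarked congruences are modulo $p$.

For $\mu\in\sM$, let $v_n(\mu)$ be the least valuation of $\mu$ on the forms $[j;y^{\mathbf e}]$ with $j\le n$, and let $v(\mu)=\min_nv_n(\mu)$. We call $\mu$ \emph{integral} if $v(\mu)\ge0$. Put $w(n,a)=\mu[n;y_1\cdots y_a]$, which vanishes unless $n+a\equiv\varepsilon\bmod2$. In cohomology,
\begin{equation}\label{parts}
[n+1;y_iy^{\mathbf e}]-[n+1;y_i^{-1}y^{\mathbf e}]=e_i[n;y^{\mathbf e}],\qquad[n+1;gh]=n[n;h].
\end{equation}
By \eqref{parts} and symmetry, $\mu[n;y^{\mathbf e}]$ is an integer combination of the $w(j,a)$, where $j\le n$ and $a$ is at most the number of nonzero $e_i$. Moreover,
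\begin{equation}\label{rec}
2(k-a)w(n+1,a+1)+2a\,w(n+1,a-1)=(n-a)w(n,a)\qquad(0\le a\le\min(n,k)).
\end{equation}

Suppose that $\mu$ has level $n$. Starting from $2k\,w(1,1)=\mu(\D y/y)=0$, \eqref{rec} shows that $\mu$ kills all forms of order $<n$. It also gives, for even $a$,
\[
w(n,a)=\pm\frac{1\cdot3\cdots(a-1)}{(k-1)(k-3)\cdots(k-a+1)}\,w(n,0).
\]
The denominator is divisible by $p$ only if $k$ is even and $a>k-p\ge p$. It is then divisible exactly once, and the numerator contains $p$. Therefore
\begin{equation}\label{lead}
v_n(\mu)=v(w(n,0)).
\end{equation}

Let $\mu$ be integral, and reduce $\Phi_n=\sum_{a=0}^\sigma\binom\sigma aw(n,a)X^{\sigma-a}Y^a$ modulo $p$. Since $k\equiv\sigma$, for $n\ge\sigma$ the recursion \eqref{rec} becomes
\begin{equation}\label{ladder}
2(X\partial_Y+Y\partial_X)\Phi_{n+1}=(n-Y\partial_Y)\Phi_n.
\end{equation}
The next lemma solves this system with the asymptotic series of $I_0K_0$, whose powers generate the Crandall numbers \cite{Z1}.

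\begin{lemma}[Crandall's series modulo $p$]\label{lem:ladder}
Let the $\Phi_n$ be binary forms of degree $\sigma$ over $\mathbb F_p$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $\Phi_{n-1}=0\ne\Phi_n$, and \eqref{ladder} holds at the indices $n-1$ and $n$, then $n\equiv\rho$ and $\Phi_n$ is a multiple of $(X^2-Y^2)^\rho$.
\item If $\Phi=\sum\Phi_nx^n$ is a nonzero polynomial divisible by $x^{\rho+1}$, and \eqref{ladder} holds at all indices, then $\deg_x\Phi\ge p(\rho+1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The operator $X\partial_Y+Y\partial_X$ has eigenvectors $(X+Y)^{\sigma-l}(X-Y)^l$, with distinct eigenvalues $\sigma-2l$. So $\Phi_n$ is a multiple of $(X^2-Y^2)^\rho$. Since $-2Y^2=(X^2-Y^2)-\frac12[(X+Y)^2+(X-Y)^2]$, the component of $Y\partial_Y\Phi_n$ along the kernel is $\rho\Phi_n$. This proves (a).

The system \eqref{ladder} says that the derivation $x^2\partial_x-xY\partial_Y-2(X\partial_Y+Y\partial_X)$ kills $\Phi$. Direct substitution shows that it kills
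\[
\Psi=\sum_{\substack{1\le n\le p\\ n\text{ odd}}}s_nx^n\Bigl(X^2+\frac n2xXY+\frac n{n-2}Y^2\Bigr),\qquad s_1=1,\quad s_{n+2}=\frac{n^3s_n}{16(n+1)}.
\]
This polynomial has lowest term $x(X^2-Y^2)$ and degree $p$ in $x$. By the differential equation, its order of vanishing at any $x_0\ne0$ is a multiple of $p$. As $\deg(\Psi/x)=p-1$, it does not vanish there.

Using (a) to remove lowest terms one at a time, we find $\Phi=f\Psi^\rho$ with $f\in x^p\mathbb F_p[[x^p]]$. This $f$ is rational, and it has no pole at any $x_0\ne0$. So it is a polynomial of degree at least $p$, which proves (b).
\end{proof}

\begin{lemma}[Extra divisibility]\label{lem:gain}
Let $\mu\in\sM$ be integral of level $n$, where $R<n<k+1-R$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $n\ne k/2$, then $v_n(\mu)\ge1$.
\item If $k$ is even and $n>p+\sigma$, then $v_n(\mu)\ge2$ and $v_{n+1}(\mu)\ge1$.
\end{enumerate}
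\end{lemma}
\begin{proof}
In (a) we have $n\not\equiv\rho$, so Lemma~\ref{lem:ladder}(a) and \eqref{lead} apply. This uses integrality only in orders $\le n+1$.

In (b), the shifted array $w(j+p,a+p)$, $0\le a\le\sigma$, also satisfies \eqref{ladder} for $j\ge\sigma$. By (a), it vanishes modulo $p$ at $j=n-p$. Since $n+1\not\equiv\rho$, Lemma~\ref{lem:ladder}(a) gives $w(n+1,a)\equiv0$ for $p\le a\le p+\sigma$.

For even $a$, \eqref{rec} reads $(k-a)w(n+1,a+1)+a\,w(n+1,a-1)\equiv0$. Here $a$ is a unit for $0<a<p$, and $k-a$ is a unit for $p+\sigma<a<k$. So the congruence spreads to all $a$, and $v_{n+1}(\mu)\ge1$. Applying (a) to $\mu/p$ gives $v_n(\mu)\ge2$.
\end{proof}

On MW cohomology, $\sC$ is induced by $\psi(\sum a_{\mathbf e}y^{\mathbf e})=\sum a_{p\mathbf e}y^{\mathbf e}$. Write $g^p=g(y^p)+p\theta$, where $\theta$ has integer coefficients, and put $N=\lceil n/p\rceil$. Expanding $g^{-n}=g^{pN-n}(g(y^p)+p\theta)^{-N}$ gives
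\begin{equation}\label{cartier}
\sC[n;h]=\frac{(n-1)!}{(N-1)!}\sum_{r\ge0}\frac{(-p)^r}{r!}\bigl[N+r;\psi(hg^{pN-n}\theta^r)\bigr].
\end{equation}
The prefactor has valuation $N-1$. Consequently,
\begin{equation}\label{weak}
v(\mu\circ\sC)\ge\min_{j\ge1}\{v_j(\mu)+j-1-v((j-1)!)\}.
\end{equation}

\begin{lemma}[Improved estimate]\label{lem:strong}
Let $k$ be even, let $\mu\in\sM$, and suppose that $\mu\circ\sC$ has level $>\sigma$.
\begin{enumerate}[label=\rm(\alph*)]
\item We have $v(\mu\circ\sC)\ge\min_{j>\rho}\{v_j(\mu)+j-1-v((j-\rho-1)!)\}$.
\item If $\mu$ is integral of level $n$, with $p\le n<M$, then $v(\mu\circ\sC)\ge n+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\mu'$ be a multiple of $\mu\circ\sC$ with $v(\mu')=0$. By \eqref{decay}, there is a largest $n_1$ for which some $\mu'[n_1;y^{\mathbf e}]$ is a unit. By \eqref{parts}, $p$ divides every $e_i$.

Suppose that $n_1\le p\rho$. Then at most $\rho$ of the $e_i$ are nonzero. So the polynomial $\Phi$ attached to $\mu'$ is nonzero, divisible by $x^{\sigma+1}$, and of degree at most $p\rho$. This contradicts Lemma~\ref{lem:ladder}(b). Hence $v(\mu\circ\sC)$ is attained on a form with $N>\rho$, and (a) follows from \eqref{cartier}.

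(b) The factorial in (a) has valuation $0$ for $j\le M$, and valuation $1$ for $M<j\le M+p$. Larger $j$ give values above $M$. Lemma~\ref{lem:gain}(a) gives $v_n(\mu)\ge1$, so $v(\mu\circ\sC)\ge n$.

Put $l=n+1-p$, and apply $\mu$ to the expansion \eqref{cartier} of $\sC[pl;1]$. All terms with $r\ne p$ have valuation at least $n$, and the coefficient at $r=p$ has valuation $n-1$. Since $\psi(\theta^p)\equiv\theta$, it follows that $\mu[n+1;\theta]\equiv0$.

Now $[n+1;g^p]$ is a multiple of $\omega_l$, which $\mu$ kills. By \eqref{parts} and \eqref{rec},
\begin{align*}
-p\,\mu[n+1;\theta]=2k\,\mu[n+1;y_1^p]&=2k\,w(n+1,1)+2k\bigl(2+4+\dots+(p-1)\bigr)w(n,0)\\
&=(n-M+Mp^2)\,w(n,0).
\end{align*}
The last coefficient is a unit, so $v_n(\mu)\ge2$ by \eqref{lead}. Solving \eqref{rec} for the $w(n+1,a+1)$, with $a$ even, requires only one division by $p$, at $a=\sigma$. Hence $v_{n+1}(\mu)\ge1$.

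If $n=M-1$, we also have $v_{n+2}(\mu)\ge1$. Indeed, $M+1\not\equiv\rho$, so Lemma~\ref{lem:ladder}(a) gives $w(M+1,0)\equiv0$. This spreads to all $a$ by \eqref{rec}, since $k-a$ is a unit for odd $a\le M$. In every case, each term of the minimum in (a) is now at least $n+1$.
\end{proof}

\begin{proposition}\label{prop:near}
Let $W\ne0$ be balanced and $\sC$-stable, with $\widetilde W\subseteq\sM$. Then $\dim W=O(R)$, and $W$ has a level $\le R$.
\end{proposition}
\begin{proof}
The lattice of integral elements of $\widetilde W$ has a basis $(\mu_n)$ indexed by the levels of $W$, with $\mu_n$ of level $n$. Put $\beta(n)=v(\mu_n\circ\sC)$. Then
\begin{equation}\label{det}
\sum_n\beta(n)\le v\bigl(\det\sC|_{\widetilde W}\bigr)=\frac{k-1}2\dim W+\begin{cases}M-1,&\text{resonant case},\\0,&\text{otherwise},\end{cases}
\end{equation}
because $\sC$ is a similitude of $W$. By \eqref{weak}, we always have $\beta(n)\ge n-3$.

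Let $k$ be odd. The right side of \eqref{det} is $\sum_n(n-1)$. If $R<n<k+1-R$, then $n<p$, and Lemma~\ref{lem:gain}(a) with \eqref{weak} gives $\beta(n)\ge n$. There are only $O(R)$ other levels, and both assertions follow.

Let $k$ be even. Each pair of levels $n<n^*$ contributes $k-1$ to the right side of \eqref{det}. If $R<n<p$, then $n^*>p+\sigma$. Lemma~\ref{lem:gain} and \eqref{weak} give $\beta(n)\ge n$ and $\beta(n^*)\ge n^*$, so the pair contributes at least $k$ to the left side. There are only $O(R)$ other pairs, whence $\dim W=O(R)$.

Suppose finally that $W$ has no level $\le R$. Then Lemma~\ref{lem:strong} applies to all of $\widetilde W$. For the remaining pairs, which have $p\le n<M$, it gives $\beta(n)\ge n+1$. Lemma~\ref{lem:gain}(a) and \eqref{weak} give $\beta(n^*)\ge n^*-1$. So every pair contributes at least $k$. In the resonant case, Lemma~\ref{lem:strong}(a) also gives $\beta(M)\ge M-1$. This contradicts \eqref{det}.
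\end{proof}

\section{Applications to sum rules of Bessel moments}
\subsection{Broadhurst--Roberts conjecture}\label{sec:BR}
We now play Propositions~\ref{prop:far} and \ref{prop:near} against each other.

\begin{theorem}[Motivic Galois group]\label{thm:G}
There is a constant $k_0$ such that, for all $k\ge k_0$ and both values of $\varepsilon$, we have $G=\mathrm{GO}(V)$ if $k$ is odd and $G=\mathrm{GSp}(V)$ if $k$ is even.
\end{theorem}
\begin{proof}
At the prime $p$ of \S\ref{sec:cartier} we have $m=1$, and Lemma~\ref{lem:nodes} applies. So $E$ is a line, and it does not kill the first basis vector. For odd $k$, inertia acts through the reflection $\tau$ in $E$.

We first observe that
\begin{equation}\label{cris}
W\text{ balanced and $\sC$-stable},\quad E\subseteq W^\perp\quad\Longrightarrow\quad\widetilde W\subseteq\sM.
\end{equation}
For odd $k$, this holds because $\sM=E^\perp$ is the fixed space of $\tau$. For even $k$, exactly one eigenvalue on $H^\vee$ has modulus $>p^{(k-1)/2}$, namely the one dual to the eigenvalue on $E$. By \ref{K5}, $\sM$ is the sum of the other generalized eigenspaces. The eigenvalue on $E$ does not occur on $W$, so neither does its dual. This proves \eqref{cris}.

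\emph{Irreducibility.} Suppose that $V^\vee=W\oplus W^\perp$ is a nontrivial $G$-stable decomposition over $\Qb$. The line $E$ lies in one summand, say $W^\perp$, which then has the lowest level. By Proposition~\ref{prop:far}, $W$ has no level $\le R$. This contradicts \eqref{cris} and Proposition~\ref{prop:near}.

\emph{Irreducibility under $G^\circ$.} The irreducible $G^\circ$-submodules of $V^\vee\otimes\Qb$, which we call blocks, are pairwise non-isomorphic. The group $G$ permutes them transitively. Assume that there are at least two.

Let $k$ be even. The transvection of \ref{K3} lies in $G^\circ$, so it preserves all blocks. The block on which it acts nontrivially is not isotropic. Hence all blocks are balanced. A power of $\sC$ lies in $G^\circ$ and has $E$ as an eigenspace. So $E$ lies in one block $W_0$, which is $\sC$-stable.

Let $k$ be odd. If $\tau$ preserves all blocks, the anisotropic line $E$ lies in one block $W_0$, which is balanced and $\sC$-stable. Otherwise $\tau$ interchanges exactly two blocks, and they are lines. Their sum $W_0$ contains $E$. It is balanced and $\sC$-stable, because duality and $\sC$ commute with $\tau$.

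In all cases, $W=W_0^\perp$ has dimension at least $\frac12\dim V$. This contradicts \eqref{cris} and the bound $\dim W=O(R)$.

\emph{Conclusion.} The derived Lie algebra of $G$ is thus semisimple, irreducible, and normalized by a reflection or a transvection. Any such Lie algebra is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$ \cite[Theorem 1.4]{Ka2}. It preserves our pairing, so $G$ contains $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$. Finally, $G$ contains the scalars, and also $\tau$ if $k$ is odd.
\end{proof}

\subsection{Converse of the B$^3$G and Crandall sum rules}\label{sec:sum}
By \ref{K4}, the moments with $a\in A$ lift to the algebra of formal periods, which contains $\Qb[\pi]$. The moment $\IKM(M,M;c)$ in \eqref{Z} lifts as well, and \eqref{Z} is a relation between homology classes \cite{FSY2,CY}. In the next theorem, all moments are formal periods.

\begin{theorem}[Completeness of the sum rules]\label{thm:converse}
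Let $k\ge k_0$.
\begin{enumerate}[label=\rm(\alph*)]
\item Fix $c\ge0$. Consider the constant $1$, the moments $\IKM(a,k-a;c)$ with $a\in A$, and $\IKM(k/2,k/2;c)$ if it occurs in \eqref{Z}. Every $\Qb(\pi)$-linear relation among them is a multiple of \eqref{Z} or \eqref{Y}. In particular, there is none if $k$ is odd, or if $k=2M$, $c\equiv M\bmod2$ and $c\ge M$.
\item Outside the resonant case, let $d=\dim V$. The $d^2$ moments $\IKM(a,k-a;n-1)$, with $a\in A$ and $n$ a level, are linearly independent over $\Qb(\pi)$. Their algebraic relations over $\Qb(\pi)$ are generated by the quadratic relations coming from \ref{K2}, together with the value of their determinant if $k$ is odd.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $S$ be the derived group of the identity component of the motivic Galois group of $\Q$. It fixes $\Qb[\pi]$ and acts trivially on $H/V$. By Theorem~\ref{thm:G}, it maps onto $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$. A formal relation remains true numerically when each de Rham class $\omega$ is replaced by $s\omega$, for any $s\in S(\mathbb C)$.

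(a) Use \eqref{Z} to eliminate $a=k/2$, and put $\omega=\omega_{c+1}$. A relation then says that $\gamma=\sum_{a\in A}\lambda_a\gamma_a$ kills $s\omega-\omega$ for all $s$. These vectors span an $S$-submodule of $V$.

If that submodule were zero, $\omega$ would span the space of $S$-invariants of $H$, a submotive of rank one. All its periods would then be rational multiples of one number. But by \ref{K4}, its periods over $\gamma_1$ and $\gamma_2$ are nonzero, and respectively imaginary and real. So $\gamma$ kills $V$.

Outside the resonant case, this forces $\gamma=0$. In the resonant case, it confines $\gamma$ to a line, and we must check that this line gives \eqref{Y}. The class defining \eqref{Y} is proportional to a rational one, and it kills $\omega_n$ for $n<M$. These vectors span the upper half of the Hodge filtration of $V$, which has odd weight. The class therefore also kills the complex conjugate half, hence all of $V$.

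(b) The moments form a period matrix of $V$, up to rescaling rows and columns. The $S$-orbit of this matrix is a coset of $\mathrm{SO}(V)$ or $\mathrm{Sp}(V)$. By Burnside's theorem, the coset spans the space of all matrices. Its ideal is generated by the stated equations. These hold formally, since the pairing is motivic and $\det V$ is a Tate twist of a character of finite order.
\end{proof}

\noindent\textbf{Remark.} The B$^3$G sum rule always belongs to the non-resonant case. So (b) also settles the relations that mix different exponents $c\equiv M\bmod2$. For $a\in A\cup\{M\}$, all linear relations follow from \eqref{Z} and from the reduction of each $\omega_{c+1}$ to the basis in \ref{K1}.\medskip

Several questions remain open. We have not computed $k_0$, so Conjecture~\ref{conj} is left undecided for finitely many $k$. The identity for $k=5$ quoted in the introduction shows that the numerical form of Theorem~\ref{thm:converse}(a) needs some lower bound on $k$. Theorem~\ref{thm:converse} omits $\IKM(0,k;c)$ for odd $c$, and $\IKM(M,M;c)$ in the resonant case. We have also not decided whether the extension in \ref{K1} splits. Thus analogues of $9\pi^2\IKM(4,4;1)=14\IKM(2,6;1)$, and of Zhou's exceptional rule $\IKM(2,6;1)=72\IKM(2,6;3)$ \cite{Z2}, are not excluded for large $k$.

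\end{document}
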